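\documentclass{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\kbar}{\overline k}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\beps}{\overline\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gauss}[3]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{#3}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\charac}{char}
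\numberwithin{equation}{section}

\title[Counting mod $p$ Galois representations over local fields]
{Counting mod $p$ Galois representations over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Qp$ and let $k$ be a finite field of
characteristic $p$. We give a closed formula for the number of continuous
representations $G_K\to\GL_n(k)$, for all $K$, $k$ and $n$. It is a weighted
count of the conjugacy classes of $\GL_n(k_0)$, where $k_0$ is the
intersection of $k$ with the residue field of $K$. We also count the
representations with a given determinant or a given semisimplification.
This determines the number of points of the Emerton--Gee stack over every
finite field, and the exact dimensions of the loci where the obstructions to
lifting extensions occur.
\end{abstract}

\maketitle
\tableofcontents

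\section{Introduction}\label{sec:introduction}

Let $K$ be an extension of $\Qp$ of finite degree $d$, with absolute Galois
group $G_K$, and let $k$ be a field of characteristic $p$ with $q$ elements.
Luo \cite{Luo26} recently showed that each continuous representation
$\rhobar:G_K\to\GL_n(k)$ lifts to the Witt ring $W(k)$. Earlier, Emerton and
Gee \cite{EG} had produced crystalline lifts with larger coefficients. They
did so by assembling all $\rhobar$ into an algebraic stack and estimating the
size of this stack and of its obstruction loci. We ask for the exact size.

\begin{question}
How many continuous representations $\rhobar:G_K\to\GL_n(k)$ are there? How
many of them have a prescribed determinant, semisimplification, or
obstruction group?
\end{question}

Let $q_K$ be the order of the residue field of $K$, and put
\[
 k_0=\{a\in k\mid a^{q_K}=a\},\qquad r=|k_0|.
\]
So $k_0$ is the residue field of $K$ once $k$ is large enough. For a conjugacy
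class $C$ of $\GL_n(k_0)$, let $\dim C$ be the dimension of the corresponding
orbit of the algebraic group $\GL_n$. It is an even integer. Define
\[
 P_n(t)=\sum_{C}t^{(\dim C)/2},\qquad P_0(t)=1,
\]
where $C$ runs through the conjugacy classes of $\GL_n(k_0)$. Our main theorem
says that this polynomial answers the first question.

\begin{theorem}\label{thm:main}
For every prime $p$, every finite extension $K/\Qp$, every finite field $k$ of
characteristic $p$ and every $n\geq1$, we have
\[
 \frac{|\Hom_{\mathrm{cts}}(G_K,\GL_n(k))|}{|\GL_n(k)|}=P_n(q^d).
\]
Equivalently, if $M_n$ denotes the left-hand side and $M_0=1$, then
\[
 \sum_{n\geq0}M_n\,q^{-d\binom n2}x^n
 =\prod_{s\geq1}\frac{1-q^{-d\binom s2}x^s}{1-r\,q^{-d\binom s2}x^s}.
\]
\end{theorem}

For instance,
\[
 P_2(t)=(r-1)(rt+1),\qquad P_3(t)=(r-1)\bigl(r^2t^3+(r-1)t^2+1\bigr).
\]
The count depends on $K$ only through its degree and its residue field. In
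particular it does not depend on which $p$-power roots of unity lie in $K$,
although the group $G_K$ does.

Next we fix the determinant, which covers the groups $\SL_n(k)$. Let $X$ be
the finite group of continuous characters $G_K\to k^\times$, and let
$\beps\in X$ be the mod $p$ cyclotomic character.

\begin{theorem}\label{thm:det}
For $\delta\in X$, the number of continuous representations
$G_K\to\GL_n(k)$ with determinant $\delta$ is
\[
 \frac{|\SL_n(k)|}{r-1}\sum_{b\mid n}\ \sum_{\psi}
 \psi\bigl(\delta^{-1}\beps^{\binom n2}\bigr)\,
 q^{dn(n-n/b)/2}\,P_{n/b}(q^{db}),
\]
where $\psi$ runs through the characters $X\to\C^\times$ of order exactly $b$.
\end{theorem}

Both theorems come from a finer formula, Theorem~\ref{thm:ss}, which counts
the representations with any given semisimplification. That formula holds for
all nonarchimedean local fields of characteristic different from $p$.

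Finally, let $\cX_n$ be the underlying reduced stack of the Emerton--Gee stack
of rank $n$ for $K$. Its points over a finite field are counted with the usual
weights $1/|\Aut|$.

\begin{theorem}\label{thm:stack}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item For every finite field $k$ of characteristic $p$ we have
$\#\cX_n(k)=P_n(q^d)$.
\item Let $\alpha$ be an irreducible continuous representation of $G_K$ over
$\overline\F_p$ of dimension $a$, and let $1\leq j\leq n/a$. The locus in
$\cX_{n,\overline\F_p}$ where $\dim H^2(G_K,\rhobar\otimes\alpha^\vee)\geq j$
has dimension exactly $d\binom n2-c_j$, where
\begin{equation}\label{eq:codim}
 c_j=\min_{\nu}\Bigl\{\frac{\nu_1^2}{2}
 +\frac12\sum_{i\geq1}(\nu_i-\nu_{i+1})^2
 +d\sum_{i\geq1}\binom{a\nu_i}{2}\Bigr\}.
\end{equation}
The minimum is over all partitions $\nu=(\nu_1\geq\nu_2\geq\cdots)$ with
$\nu_1=j$ and $a\sum_i\nu_i\leq n$.
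\end{enumerate}
\end{theorem}

\subsection{Relation to previous work}

Homomorphisms from $G_K$ to a finite $p$-group were counted by Shafarevich
\cite{Sha47} when $K$ contains no primitive $p$-th root of unity, and by
Yamagishi \cite{Yam95} in the remaining case; see also \cite{GB25}. For
symmetric groups there are the formulas of Krasner \cite{Kra66}, Serre
\cite{Ser78} and Bhargava \cite{Bha07}. Kedlaya \cite{Ked07} studied
analogues for other Weyl groups. For odd $p$, the presentation of $G_K$ by
Jannsen and Wingberg \cite{JW82} reduces the count for any one finite group to
a finite search. We know of no earlier closed formula for the groups
$\GL_n(k)$ in characteristic $p$.

Emerton and Gee proved that $\cX_n$ is equidimensional of dimension
$d\binom n2$, with geometric irreducible components indexed by Serre weights
\cite[Theorem~6.5.1]{EG}. When $r=q_K$, the leading term of $P_n(t)$ is
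$r^{n-1}(r-1)t^{\binom n2}$, and its coefficient is the number of Serre
weights. So their theorem accounts for the leading term in
Theorem~\ref{thm:stack}(i). All the lower terms are determined here.

Their construction of crystalline lifts rests on a lower bound for the
codimension in Theorem~\ref{thm:stack}(ii), namely
$\lceil j^2/2+\binom{aj}{2}\rceil$; see \cite[Theorem~5.5.12]{EG}. Formula
\eqref{eq:codim} implies this bound and gives the true value. For example, if
$K=\Qp$, $a=1$, $j=2$ and $n\geq3$, then the bound is $3$ and the codimension
is $4$. Upper bounds for the dimensions of families with fixed
semisimplification are likewise central to the work of B\"ockle, Iyengar and
Pa\v{s}k\={u}nas \cite{BIP} on deformation rings.

Our starting point is the idea in \cite{Luo26} of controlling extensions by
the socle through maps from the socle to a Tate twist of the quotient. We use
it to count extensions rather than to lift them. The counting tools come from
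Hall algebras. We use Riedtmann's formula \cite{Rie94} and M\"obius inversion
over semisimple subobjects, which appears in the work of Reineke \cite{Rei06}
and in the moment method of Sawin and Wood \cite{SW22}. Sums over partitions
similar to ours occur for quivers in \cite{Hua00,BSV20}. The analogous count
for surface groups is due to Hausel and Rodriguez-Villegas \cite{HRV08}, who
use the character table of $\GL_n(k)$.

Our results are limited to $\GL_n$ and its fixed-determinant variants. They
give point counts rather than individual cohomology groups, and they do not
assert the existence of any new lifts.

\subsection{Sketch of the proof}

Fix a representation $A$. We first compute a \emph{moment}: the number of
embeddings $A\hookrightarrow V$, summed over all $V$ with weight
$1/|\Aut V|$. Sorting the embeddings by their cokernel $Q$ turns this into a
count of extensions of $Q$ by $A$. By the local Euler characteristic formula
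and Tate duality, that count is a power of $q$ times $|\Hom(A(-1),Q)|$. A map
$A(-1)\to Q$ is the same as an embedding of a quotient of $A(-1)$ into $Q$.
So the moments satisfy a closed recursion. Its solution expresses each moment
as an explicit multiple of the unknown generating series $Z$ of all
representations.

A nonzero representation has a nonzero socle. Hence a suitable alternating
sum of the moments of semisimple representations equals $1$. This identifies
$Z^{-1}$ with a sum that involves only semisimple representations and their
Tate twists.

Semisimple mod $p$ representations are tamely ramified, so they can be listed.
Their total contribution is the inverse of the zeta function of the
multiplicative group over $k_0$. Substituting this into the formula for
$Z^{-1}$ gives the infinite product in Theorem~\ref{thm:main}.

\subsection{Notation and conventions}

Unless another coefficient field is named, a \emph{representation} is a
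finite-dimensional $k$-vector space with a continuous linear action of $G_K$.
We write $\Hom(A,V)$, $\Inj(A,V)$ and $\Aut V$ for the sets of equivariant
maps, injections and automorphisms, and $\Hom_k(A,V)$ for the representation
on all linear maps. We put $V(i)=V\otimes\beps^{\,i}$. Sums over
representations are taken over isomorphism classes, except when they run over
subrepresentations of a given one. The orbit--stabilizer formula gives
\begin{equation}\label{eq:mass}
 \frac{|\Hom_{\mathrm{cts}}(G_K,\GL_n(k))|}{|\GL_n(k)|}
 =\sum_{\dim V=n}\frac1{|\Aut V|},
\end{equation}
and the same holds if we fix the determinant on both sides.

We put
\[
 (t)_m=\prod_{i=1}^m(1-t^i),\qquad
 \gauss hmt=\frac{(t)_h}{(t)_m(t)_{h-m}}\quad(0\leq m\leq h).
\]
The Gaussian binomial coefficient is $0$ for $m>h$. If $\sigma$ is
irreducible, then $\End(\sigma)$ is a finite field, and $q_\sigma$ denotes its
order. For a semisimple representation $T=\bigoplus_\sigma\sigma^{m_\sigma}$
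we define
\[
 e(T)=\prod_\sigma\frac{1}{(q_\sigma)_{m_\sigma}}.
\]
For a partition $\nu$ we write $|\nu|=\sum_i\nu_i$.

\section{Counting semisimple mod $p$ representations}\label{sec:simple}

In this section $K$ is a finite extension of $\Qp$. Fix an algebraic closure
$\kbar$ of $k$. By Iwasawa's theorem \cite[Theorem~7.5.3]{NSW}, the tame
quotient of $G_K$ is the profinite group with generators $\tau,\phi$ and the
single relation $\phi\tau\phi^{-1}=\tau^{q_K}$. The image of $\tau$ in any
finite quotient has order prime to $p$. Evaluation at $\tau$ and $\phi$
identifies $X$ with $k_0^\times\times k^\times$.

For $\zeta\in\kbar^\times$, let $m(\zeta)$ be the length of the orbit of
$\zeta$ under the $q_K$-th power map. The following classification is well
known.

\begin{lemma}\label{lem:irreducible}
For $\zeta,\lambda\in\kbar^\times$ there is an irreducible continuous
representation $\rho_{\zeta,\lambda}$ of $G_K$ over $\kbar$, unique up to
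isomorphism, on which $\tau$ has $\zeta$ as an eigenvalue and $\phi$ has
determinant $\lambda$. It has dimension $m(\zeta)$, and the eigenvalues of
$\tau$ are the elements of the orbit of $\zeta$. Every irreducible continuous
representation over $\kbar$ has this form.
\end{lemma}

\begin{proof}
Wild inertia is a normal pro-$p$ subgroup. It therefore acts trivially on any
irreducible representation in characteristic $p$. On such a representation
$\tau$ is diagonalizable, and $\phi^{-1}$ maps its $\zeta$-eigenspace onto its
$\zeta^{q_K}$-eigenspace. Let $\zeta$ be an eigenvalue and put $m=m(\zeta)$.
Choose an eigenvector $v$ of $\phi^m$ in the $\zeta$-eigenspace. Then
$v,\phi v,\dots,\phi^{m-1}v$ span a subrepresentation, so they form a basis.
The representation is thus determined by $\zeta$ and the scalar
$\phi^m=(-1)^{m-1}\det\phi$.

Conversely, for given $\zeta$ and $\lambda$ these formulas define two matrices
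over a finite field that satisfy the tame relation. The resulting
representation is irreducible, because $\phi$ permutes the one-dimensional
eigenspaces of $\tau$ transitively.
\end{proof}

There are finitely many representations over $k$ of each dimension, since $K$
has finitely many extensions of each degree. For a character
$\psi:X\to\C^\times$ we may therefore define
\[
 E_\psi(z)=\sum_{T\ \text{semisimple}}e(T)\,\psi(\det T)\,z^{\dim T}
 \in\C[[z]].
\]

\begin{proposition}\label{prop:semisimple}
If $\psi\neq1$, then $E_\psi(z)=1$. For $\psi=1$ we have
\[
 E_1(z)=\frac{1-rz}{1-z}=1+(1-r)(z+z^2+\cdots).
\]
\end{proposition}

\begin{proof}
For $t>1$, the formal series $f_t(z)=\sum_{m\geq0}z^m/(t)_m$ satisfies
$f_t(tz)=(1-z)f_t(z)$. Comparing logarithms gives
\[
 \log f_t(z)=-\sum_{j\geq1}\frac{z^j}{j(t^j-1)}.
\]
Since $E_\psi(z)=\prod_\sigma f_{q_\sigma}(\psi(\det\sigma)z^{\dim\sigma})$,
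with $\sigma$ running through the irreducible representations, we obtain
\begin{equation}\label{eq:bn}
 \log E_\psi(z)=-\sum_{n\geq1}b_n\frac{z^n}{n},\qquad
 b_n=\sum_{j\dim\sigma=n}
 \frac{\dim\sigma\cdot\psi(\det\sigma)^j}{q_\sigma^{\,j}-1}.
\end{equation}
The last sum is over pairs $(\sigma,j)$. We must show that $b_n=r^n-1$ for
$\psi=1$ and that $b_n=0$ otherwise.

The Frobenius automorphism of $\kbar/k$ sends $\rho_{\zeta,\lambda}$ to
$\rho_{\zeta^q,\lambda^q}$. Because $k$ is finite, its orbits correspond
bijectively to the irreducible representations $\sigma$ over $k$. Here
$\sigma\otimes\kbar$ is the direct sum of the members of the orbit, each taken
once, and $q_\sigma=q^c$ with $c$ the length of the orbit; see
\cite[Chapter~9]{Isa76}. Say that $(\zeta,\lambda)$ is \emph{attached} to
$\sigma$ if $\rho_{\zeta,\lambda}$ occurs in $\sigma\otimes\kbar$. Each pair is
attached to exactly one $\sigma$. Each $\sigma$ has exactly
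$c\,m(\zeta)=\dim\sigma$ attached pairs. Thus we can drop the factor
$\dim\sigma$ in \eqref{eq:bn} if we sum over attached pairs instead.

Let $(\zeta,\lambda)$ be attached to $\sigma$, and put $m=m(\zeta)$. Let
$\Omega$ be the orbit of $\zeta$ under the $r$-th power map. On any finite
subfield of $\kbar$, the $q$-th and $q_K$-th power maps together generate the
same group as the $r$-th power map. So $\Omega$ consists of $|\Omega|/m$
orbits of the $q_K$-th power map, and the $q$-th power map permutes these
cyclically.

Now $\dim\sigma$ divides $n$ if and only if $m\mid n$ and the $(n/m)$-th power
of Frobenius fixes $\rho_{\zeta,\lambda}$. By the previous paragraph, this
holds if and only if $|\Omega|$ divides $n$ and $\lambda^{q^{n/m}}=\lambda$.
In other words,
\[
 \zeta\in\F_{r^n}^\times\quad\text{and}\quad\lambda\in\F_{q^{n/m}}^\times.
\]
In that case put $j=n/\dim\sigma$. Then $q_\sigma^{\,j}=q^{n/m}$ and
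\[
 (\sigma\otimes\kbar)^{\oplus j}\simeq
 \bigoplus_{i=0}^{n/m-1}\rho_{\zeta^{q^i},\lambda^{q^i}}.
\]
On this space the eigenvalues of $\tau$ are the elements of $\Omega$, each with
multiplicity $n/|\Omega|$. Hence $(\det\sigma)^j\in X$ corresponds to
$(N\zeta,N\lambda)\in k_0^\times\times k^\times$, where the norms are those of
$\F_{r^n}/k_0$ and $\F_{q^{n/m}}/k$. It follows that
\[
 b_n=\sum_{\zeta\in\F_{r^n}^\times}\frac{1}{q^{n/m(\zeta)}-1}
 \sum_{\lambda\in\F_{q^{n/m(\zeta)}}^\times}\psi(N\zeta,N\lambda).
\]
Both norm maps are surjective homomorphisms. So $b_n=r^n-1$ if $\psi=1$, and
$b_n=0$ otherwise.
\end{proof}

\section{Tate local duality and a moment formula}\label{sec:moments}

In this section $K$ may be any nonarchimedean local field with
$\charac K\ne p$. We put $d=0$ if its residue characteristic is not $p$, and
we write $u=q^d$.

We use three standard facts about a representation $M$. The groups
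$H^i(G_K,M)$ are finite. The group $H^2(G_K,M)$ is dual to
$H^0(G_K,M^\vee(1))$. Finally,
\begin{equation}\label{eq:euler}
 \frac{|H^1(G_K,M)|}{|H^0(G_K,M)|\,|H^2(G_K,M)|}=u^{\dim M}.
\end{equation}
See \cite[Chapter~I, Theorem~2.1, Corollary~2.3 and Theorem~2.8]{Mil06}. By the
finiteness of $H^1$ and induction on the length, only finitely many
representations have a given semisimplification.

\begin{proposition}\label{prop:extension}
For any representations $A$ and $Q$, we have
\[
 \sum_V\frac{|\{\iota\in\Inj(A,V)\mid V/\iota A\simeq Q\}|}{|\Aut V|}
 =u^{\dim A\dim Q}\,\frac{|\Hom(A(-1),Q)|}{|\Aut Q|}.
\]
\end{proposition}

\begin{proof}
Put $M=\Hom_k(Q,A)$. Let $\mathcal S_V$ be the set of pairs $(\iota,\pi)$ for
which
\[
 0\longrightarrow A\xrightarrow{\ \iota\ }V\xrightarrow{\ \pi\ }Q
 \longrightarrow0
\]
is exact. The orbits of $\Aut V$ on $\mathcal S_V$ are the classes in
$H^1(G_K,M)$ whose middle term is isomorphic to $V$. The stabilizer of
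$(\iota,\pi)$ consists of the maps $1+\iota f\pi$ with
$f\in\Hom(Q,A)=H^0(G_K,M)$. Together with \eqref{eq:euler}, this gives
\[
 \sum_V\frac{|\mathcal S_V|}{|\Aut V|}
 =\frac{|H^1(G_K,M)|}{|H^0(G_K,M)|}
 =u^{\dim A\dim Q}\,|H^2(G_K,M)|.
\]
By duality, $|H^2(G_K,M)|=|\Hom(A,Q(1))|=|\Hom(A(-1),Q)|$. Each $\iota$ with
cokernel isomorphic to $Q$ belongs to exactly $|\Aut Q|$ pairs in
$\mathcal S_V$, and the formula follows.
\end{proof}

Take a variable $x_\sigma$ for each irreducible representation $\sigma$. Let
$\Lambda$ be the ring of formal $\C$-linear combinations, possibly infinite, of
monomials in these variables. An infinite sum in $\Lambda$ makes sense when
each monomial occurs in only finitely many terms. Every sum below has this
property. For a representation $V$ with Jordan--H\"older multiplicities
$[V:\sigma]$, put
\[
 x^V=\prod_\sigma x_\sigma^{[V:\sigma]},\qquad
 y(V)=u^{-\binom{\dim V}{2}}x^V.
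\]
If $V$ is an extension of $Q$ by $A$, then
\begin{equation}\label{eq:y}
 u^{\dim A\dim Q}\,y(V)=y(A)\,y(Q).
\end{equation}
We define
\[
 Z=\sum_V\frac{y(V)}{|\Aut V|},\qquad
 I(A)=\sum_V\frac{|\Inj(A,V)|}{|\Aut V|}\,y(V).
\]
Thus $I(0)=Z$. Up to a known power of $u$, the coefficient of $x^T$ in $Z$ is
the weighted number of representations with semisimplification $T$.

\begin{theorem}\label{thm:moments}
For every representation $A$, we have
\[
 I(A)=Z\cdot\sum_{(B_i)}\ \prod_{i\geq0}y\bigl((A/B_i)(-i)\bigr).
\]
The sum is over all chains $0=B_0\subseteq B_1\subseteq\cdots$ of
subrepresentations of $A$ with $B_i=A$ for large $i$.
\end{theorem}

\begin{proof}
Sort the injections in the definition of $I(A)$ by their cokernel. By
Proposition~\ref{prop:extension} and \eqref{eq:y},
\[
 I(A)=y(A)\sum_Q\frac{|\Hom(A(-1),Q)|}{|\Aut Q|}\,y(Q).
\]
Now sort the maps $A(-1)\to Q$ by their kernel $B(-1)$. This gives
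\[
 I(A)=y(A)\sum_{B\subseteq A}I\bigl((A/B)(-1)\bigr).
\]
Applying this identity $N$ times, we obtain
\[
 I(A)=\sum_{0=B_0\subseteq\cdots\subseteq B_N\subseteq A}
 I\bigl((A/B_N)(-N)\bigr)\prod_{i=0}^{N-1}y\bigl((A/B_i)(-i)\bigr).
\]
In a term with $B_N=A$, the first factor is $Z$. A term with $B_N\ne A$
involves only monomials $x^T$ with $\dim T>N$. The theorem follows on letting
$N$ tend to infinity.
\end{proof}

We now use the socle to determine $Z$ itself.

\begin{theorem}\label{thm:ss}
We have
\[
 Z^{-1}=\sum_{(T_j)}\ \prod_{j\geq1}e(T_j)\,
 \prod_{i\geq0}y\bigl((T_{i+1}\oplus T_{i+2}\oplus\cdots)(-i)\bigr).
\]
The sum is over all sequences $T_1,T_2,\dots$ of isomorphism classes of
semisimple representations with $T_j=0$ for large $j$.
\end{theorem}

\begin{proof}
For a semisimple representation $S=\bigoplus_\sigma\sigma^{m_\sigma}$, put
\[
 \mu(S)=\prod_\sigma(-1)^{m_\sigma}q_\sigma^{\binom{m_\sigma}{2}}.
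\]
Since $|\GL_m(\F_t)|=(-1)^mt^{\binom m2}(t)_m$, we have
$\mu(S)/|\Aut S|=e(S)$.

Let $V$ have socle $\bigoplus_\sigma\sigma^{h_\sigma}$. A semisimple
subrepresentation of $V$ is the same as a choice, for each $\sigma$, of a
subspace of $\End(\sigma)^{h_\sigma}$. The $q$-binomial theorem therefore gives
\begin{align*}
 \sum_{S\ \text{semisimple}}e(S)\,|\Inj(S,V)|
 &=\prod_\sigma\sum_{m=0}^{h_\sigma}(-1)^mq_\sigma^{\binom m2}
   \gauss{h_\sigma}{m}{q_\sigma}\\
 &=\prod_\sigma\prod_{i=0}^{h_\sigma-1}(1-q_\sigma^{\,i}).
\end{align*}
This equals $1$ if $V=0$. It vanishes if $V\ne0$, because then some $h_\sigma$
is positive. Multiplying by $y(V)/|\Aut V|$ and summing over $V$, we find
\[
 \sum_{S\ \text{semisimple}}e(S)\,I(S)=1.
\]
By Theorem~\ref{thm:moments}, this says that
\begin{equation}\label{eq:inverse}
 Z^{-1}=\sum_{S\ \text{semisimple}}e(S)\sum_{(B_i)}\
 \prod_{i\geq0}y\bigl((S/B_i)(-i)\bigr).
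\end{equation}

For a chain $(B_i)$ in $S$, put $T_j=B_j/B_{j-1}$. Then
$S/B_i\simeq T_{i+1}\oplus T_{i+2}\oplus\cdots$ for every $i\geq0$. The number
of chains in $S\simeq\bigoplus_jT_j$ with given quotients $T_j$ is a product of
Gaussian multinomial coefficients:
\[
 \prod_\sigma\frac{(q_\sigma)_{[S:\sigma]}}{\prod_j(q_\sigma)_{[T_j:\sigma]}}
 =\frac{\prod_je(T_j)}{e(S)}.
\]
Substituting this into \eqref{eq:inverse} proves the theorem.
\end{proof}

\begin{example}
Let $K=\Qp$ with $p>3$, and write $x_0,x_1$ for the variables of the characters
$1,\beps$. Modulo $x_0^2$, $x_1^2$ and all other variables,
Theorem~\ref{thm:ss} reads
\[
 Z^{-1}=1-\frac{x_0+x_1}{q-1}+\frac{x_0x_1}{q(q-1)^2}-\frac{x_0x_1}{q-1}.
\]
The last term comes from $T_2=\beps$. Hence the weighted number of
representations with semisimplification $1\oplus\beps$ is
$(q^2+q-1)/(q-1)^2$. This agrees with the familiar values
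$\dim H^1(G_K,\beps)=2$ and $\dim H^1(G_K,\beps^{-1})=1$.
\end{example}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:det}}\label{sec:proof}

We return to a finite extension $K$ of $\Qp$, and keep the notation $u=q^d$.
We first compute the generating series of the polynomials $P_n$.

\begin{lemma}\label{lem:classes}
We have
\[
 \sum_{n\geq0}P_n(t)\,t^{-\binom n2}x^n
 =\prod_{s\geq1}\frac{1-t^{-\binom s2}x^s}{1-r\,t^{-\binom s2}x^s}.
\]
In particular, for $n\geq1$ the leading term of $P_n(t)$ is
$r^{n-1}(r-1)t^{\binom n2}$.
\end{lemma}

\begin{proof}
Let $f$ run through the monic irreducible polynomials over $k_0$ with
$f(0)\ne0$. A conjugacy class $C$ of $\GL_n(k_0)$ corresponds to a family of
partitions $\nu^f$ with $\sum_f\deg f\cdot|\nu^f|=n$. We take $\nu^f$ to be the
transpose of the partition that lists the sizes of the Jordan blocks at a root
of $f$. The centralizer then has dimension $\sum_f\deg f\sum_i(\nu_i^f)^2$; see
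\cite[Chapter~IV, Section~2]{Mac95}. Therefore
\[
 \binom n2-\frac{\dim C}{2}=\sum_f\deg f\sum_i\binom{\nu_i^f}{2}.
\]
So the series on the left of the lemma equals
\[
 \prod_{s\geq1}\prod_f\Bigl(1-\bigl(t^{-\binom s2}x^s\bigr)^{\deg f}\Bigr)^{-1}.
\]
Counting monic polynomials with nonzero constant term gives
$\prod_f(1-z^{\deg f})^{-1}=(1-z)/(1-rz)$. This proves the identity. The leading
term of $P_n$ comes from the factor with $s=1$.
\end{proof}

\begin{theorem}\label{thm:twisted}
Let $\psi:X\to\C^\times$ be a character of order $b$. If $b$ divides $n$, then
\[
 \sum_{\dim V=n}\frac{\psi(\det V)}{|\Aut V|}
 =\psi(\beps)^{\binom n2}\,u^{n(n-n/b)/2}\,P_{n/b}(u^b).
\]
If $b$ does not divide $n$, then the sum is zero.
\end{theorem}

\begin{proof}
The substitution $x_\sigma\mapsto\psi(\det\sigma)x^{\dim\sigma}$ defines a ring
homomorphism $\Lambda\to\C[[x]]$. Put $y_s=u^{-\binom s2}x^s$, so that $y(V)$ is
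sent to $\psi(\det V)y_{\dim V}$. Let $Z_\psi$ be the image of $Z$. We apply
this homomorphism to Theorem~\ref{thm:ss}.

Consider a sequence $(T_j)$, and put $m_j=\dim T_j$ and
$s_i=m_i+m_{i+1}+\cdots$. The representation $T_j$ occurs in the corresponding
term with the twists $0,-1,\dots,-(j-1)$. So the image of that term is
\[
 \prod_{j\geq1}\Bigl(e(T_j)\,\psi(\det T_j)^j\,
 \psi(\beps)^{-\binom j2m_j}\Bigr)\prod_{i\geq1}y_{s_i}.
\]
Fix the dimensions $m_j$ and sum over the $T_j$. The sum of
$e(T_j)\psi(\det T_j)^j$ is the coefficient of $z^{m_j}$ in $E_{\psi^j}(z)$. By
Proposition~\ref{prop:semisimple}, this coefficient is
\[
 \begin{cases}
 1&\text{if }m_j=0,\\
 1-r&\text{if }m_j>0\text{ and }b\mid j,\\
 0&\text{otherwise.}
 \end{cases}
\]
Thus only sequences $(m_j)$ supported on multiples of $b$ contribute. These
correspond bijectively to partitions $\nu$, by
$\nu_i=\sum_{j\geq i}m_{bj}$. The sequence $(s_i)$ is obtained from $\nu$ by
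repeating each part $b$ times. The number of nonzero $m_j$ is the number
$\kappa(\nu)$ of distinct positive parts of $\nu$.

Put $\eta=\psi(\beps)^{\binom b2}$, so that $\eta^2=1$. The identity
$\binom{bj}{2}=j\binom b2+b^2\binom j2$ gives
\begin{equation}\label{eq:sign}
 \psi(\beps)^{\binom{bj}{2}}=\eta^j.
\end{equation}
Since $\sum_jj\,m_{bj}=|\nu|$, the powers of $\psi(\beps)$ multiply to
$\eta^{|\nu|}$. We conclude that
\begin{align*}
 Z_\psi^{-1}
 &=\sum_\nu(1-r)^{\kappa(\nu)}\prod_i\eta^{\nu_i}y_{\nu_i}^{\,b}\\
 &=\prod_{s\geq1}\Bigl(1+(1-r)\frac{\eta^sy_s^b}{1-\eta^sy_s^b}\Bigr)
 =\prod_{s\geq1}\frac{1-r\eta^sy_s^b}{1-\eta^sy_s^b}.
\end{align*}
Now apply Lemma~\ref{lem:classes} with $t=u^b$ and with $\eta x^b$ in place of
$x$. It yields
\[
 Z_\psi=\sum_{m\geq0}\eta^m\,u^{-b\binom m2}P_m(u^b)\,x^{bm}.
\]
The sum in the theorem is $u^{\binom n2}$ times the coefficient of $x^n$ in
$Z_\psi$. It therefore vanishes unless $n=bm$ for some $m$. In that case
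$\binom n2-b\binom m2=n(n-m)/2$, and $\eta^m=\psi(\beps)^{\binom n2}$ by
\eqref{eq:sign}. This gives the stated value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\psi=1$ in Theorem~\ref{thm:twisted} and use \eqref{eq:mass}. The product
formula then follows from Lemma~\ref{lem:classes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
By \eqref{eq:mass} and the orthogonality relations on $X$, the number in
question is
\[
 \frac{|\GL_n(k)|}{|X|}\sum_\psi\psi(\delta)^{-1}
 \sum_{\dim V=n}\frac{\psi(\det V)}{|\Aut V|}.
\]
Since $|X|=(r-1)(q-1)$, the claim follows from Theorem~\ref{thm:twisted}.
\end{proof}

\begin{example}
Let $K=\Q_2$, $k=\F_2$ and $n=3$. Then $P_3(2)=37$, so there are
$168\cdot37=6216$ representations. We can check this against the tables of
$2$-adic fields \cite{JR06}. For each type $H$ of solvable subgroup of
$\GL_3(\F_2)$, the second row below gives the number of such subgroups. The
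third row gives the number of surjections $G_{\Q_2}\to H$.
\[
 \begin{array}{ccccccccccc}
 1&C_2&C_3&C_4&C_2^2&S_3&C_7&D_8&A_4&C_7\rtimes C_3&S_4\\ \hline
 1&21&28&21&14&28&8&21&14&8&14\\
 1&7&2&24&42&6&6&144&24&42&72
 \end{array}
\]
The products of the two rows add up to $6216$.
\end{example}

\section{Proof of Theorem \ref{thm:stack}}\label{sec:stack}

We need the following facts from \cite{EG}; see Theorem~1.2.1 and Sections~3.6
and~5.1 there. The stack $\cX_n$ is algebraic and of finite type over $\F_p$.
For a finite field $k$ of characteristic $p$, the groupoid $\cX_n(k)$ is
equivalent to the groupoid of $n$-dimensional representations over $k$, and the
stabilizers are affine. Galois cohomology is computed in families by a perfect
complex in degrees $0$, $1$ and $2$, so the loci in part (ii) are closed.

We also use the Lang--Weil estimate for stacks. Let $\cY$ be a nonempty
algebraic stack of finite type over a finite field, with affine stabilizers.
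Then $\#\cY(\F_q)/q^{\dim\cY}$ tends to a positive limit as $\F_q$ runs through
the extensions of a suitable finite field. Indeed, $\cY$ is stratified by
quotients $[Y/\GL_N]$ \cite[Proposition~3.5.9]{Kre99}. Such a quotient has
$|Y(\F_q)|/|\GL_N(\F_q)|$ points, and \cite{LW54} applies to $Y$.

\begin{proof}[Proof of Theorem~\ref{thm:stack}]
Part (i) follows from Theorem~\ref{thm:main} and \eqref{eq:mass}.

For part (ii), let $k$ run through the finite fields that contain the residue
field of $K$ and a fixed field of definition of $\alpha$. Then $r=q_K$, so the
polynomials $P_m$ do not depend on $k$. Put $\beta=\alpha(1)^\vee$ and
$h(V)=\dim\Hom(\beta,V)$. Tate duality gives
\[
 \dim H^2(G_K,V\otimes\alpha^\vee)=\dim\Hom(V,\alpha(1))=h(V^\vee).
\]
The map $V\mapsto V^\vee$ preserves dimensions and the orders of automorphism
groups. So the locus in question has $\sum_{i\geq j}L_i$ points over $k$, where
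\[
 L_i=\sum_{\dim V=n,\ h(V)=i}\frac1{|\Aut V|}.
\]
Note that $L_i=0$ for $i>n/a$.

As $\beta$ is absolutely irreducible, we have
$|\Inj(\beta^{\oplus j},V)|=|\GL_j(k)|\gauss{h(V)}{j}{q}$. We apply
Theorem~\ref{thm:moments} to $A=\beta^{\oplus j}$ and substitute
$x_\sigma\mapsto x^{\dim\sigma}$. A chain $(B_i)$ determines a partition $\nu$
with $\nu_1=j$, by $\dim(A/B_i)=a\nu_{i+1}$. Exactly
$\prod_i\gauss{\nu_i}{\nu_{i+1}}{q}$ chains give the same $\nu$. Comparing the
coefficients of $x^n$ and using Theorem~\ref{thm:main}, we get
\begin{equation}\label{eq:locus}
 \sum_{i\geq j}\gauss ijq L_i
 =\frac{u^{\binom n2}}{|\GL_j(k)|}\sum_\nu
 \frac{P_{n-a|\nu|}(u)}{u^{\binom{n-a|\nu|}{2}}}
 \prod_{i\geq1}\gauss{\nu_i}{\nu_{i+1}}{q}u^{-\binom{a\nu_i}{2}}.
\end{equation}
Here $\nu$ runs through the partitions with $\nu_1=j$ and $a|\nu|\leq n$.

Put $D=d\binom n2$. By Lemma~\ref{lem:classes}, the term of $\nu$ in
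\eqref{eq:locus} is asymptotic, as $q\to\infty$, to a positive constant times
$q^{D-c(\nu)}$, where
\begin{align*}
 c(\nu)&=j^2-\sum_{i\geq1}\nu_{i+1}(\nu_i-\nu_{i+1})
 +d\sum_{i\geq1}\binom{a\nu_i}{2}\\
 &=\frac{\nu_1^2}{2}+\frac12\sum_{i\geq1}(\nu_i-\nu_{i+1})^2
 +d\sum_{i\geq1}\binom{a\nu_i}{2}.
\end{align*}
Hence \eqref{eq:locus} is asymptotic to $\gamma_jq^{D-c_j}$ for some
$\gamma_j>0$. In particular, $L_i=O(q^{D-c_i})$ for all $1\leq i\leq n/a$.

It remains to show that the terms with $i>j$ on the left of \eqref{eq:locus}
are negligible. Let $j<i\leq n/a$, and let $\nu$ be a partition that attains
the minimum $c_i$. Replace each part of $\nu$ by its minimum with $j$. The new
partition is allowed in the definition of $c_j$. The replacement does not
increase any part, or any difference of consecutive parts. Therefore
\[
 c_i-c_j\geq\frac{i^2-j^2}{2}>j(i-j).
\]
Since $\gauss ijq=O(q^{j(i-j)})$, we obtain $\gauss ijq L_i=o(q^{D-c_j})$. It
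follows that $\sum_{i\geq j}L_i$ is asymptotic to $\gamma_jq^{D-c_j}$. By the
Lang--Weil estimate, the locus has dimension $D-c_j$.
\end{proof}

\section*{Declaration of AI use}
This paper, including its proofs, was produced by an AI system.

\end{document}
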